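# The projective dimension of n quadrics: the sharp exponential rate

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $B(n)$ be the largest projective dimension of a quotient of a polynomial ring by $n$ quadrics. Huneke, Mantero, McCullough and Seceleanu proved $B(4)=6$. We prove $B(n)\le 2^n$ over every field, and $B(n)=2^{n-o(n)}$ in characteristic zero. The growth is exponential in every characteristic. The conjectured bound $h(n-h+1)$ for ideals of height $h$ fails for every $n\ge7$. For forms of arbitrary degree, no Stillman bound is primitive recursive.

## 1. Introduction

Fix a field $k$. Let $B(n,d)$ be the supremum of $\operatorname{pd}(S/I)$, where $S$ is a polynomial ring over $k$ and $I$ is generated by at most $n$ forms of degree $d$. It is finite by Ananyan and Hochster's solution of Stillman's problem [2]. Put $B(n)=B(n,2)$.

### Previous results

- Huneke, Mantero, McCullough and Seceleanu proved $B(4)=6$ [7].
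- The best upper bound for general $n$ was $B(n)\le 2^{n+1}(n-2)+4$, due to Ananyan and Hochster [3, Theorem 1.11].
- McCullough [9] constructed ideals of $n$ quadrics with height $h$ and projective dimension $h(n-h+1)$. This gave the best lower bound, $B(n)\ge\lfloor (n+1)^2/4\rfloor$.
- It was asked in [6, Question 6.2] and [7], and conjectured in [3, Conjecture 11.4], that every ideal of $n$ quadrics of height $h$ satisfies
$$\operatorname{pd}(S/I)\le h(n-h+1).\tag{1}$$
This holds for $h\le2$ [6] and for $n\le4$ [7]. For $h=3$, Greif, Mantero and McCullough [5] recently proved the bound $\max\{3n+1,4n-10\}$.
- In general degree, Ananyan and Hochster conjectured $B(n,d)\le C_dn^d$ (see [3] and [5, §1]). Caviglia, Liang and Meng [4] gave an upper bound involving $d^2+d-2$ Knuth arrows.

### New results

Our main theorem extends the tight bound for four quadrics to a bound for all $n$ whose exponential rate is optimal.

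**Theorem A.** *Over every field, $B(n)\le2^n$. In characteristic zero,*
$$\lim_{n\to\infty}B(n)^{1/n}=2 .$$

For five quadrics this lowers the general upper bound from $196$ to $32$.

**Theorem B.** *Let $k$ be any field.*

1. *We have $\liminf_{n\to\infty} B(n)^{1/n}\ge3^{1/3}$.*
2. *For every $n\ge7$ there is an ideal of $n$ quadrics of height $n-1$ with $\operatorname{pd}(S/I)\ge3n-8>2(n-1)$. Thus (1) fails for every $n\ge7$.*

**Theorem C.** *Over any field there is $n_0$ such that $B(n_0+2t,d)\ge 2\uparrow^{d-1}t$ for all $d\ge2$ and $t\ge0$. In particular, $B(n,3)$ is at least a tower of height linear in $n$, and $B(n,d)$ has no primitive recursive upper bound.*

We do not decide (1) for $n=5,6$, nor the exact growth rate in positive characteristic.

The upper bound combines the Ananyan–Hochster procedure of absorbing quadrics of low rank [1, 3] with a classical Gauss sum count. The lower bounds start from the socle argument of McCullough [9], which we make iterable. We also use the standard encoding of straight-line programs by quadratic equations.

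## 2. The upper bound

In this section we may assume that $k$ is algebraically closed. For a quadratic form $q$ on a vector space $E$, put
$$b_q(x,y)=q(x+y)-q(x)-q(y),\qquad \operatorname{Rad}q=\{x\in\operatorname{rad}b_q: q(x)=0\}.$$
Let $W(q)$ be the space of linear forms vanishing on $\operatorname{Rad}q$. Then $q\in k[W(q)]$, and we set $\operatorname{rank}q=\dim W(q)$.

Two standard facts hold in every characteristic. The radical of $b_q$ on $E/\operatorname{Rad}q$ has dimension at most one. Also, $\operatorname{rank}q\le2e$ if and only if $q$ is a sum of $e$ products of linear forms.

**Lemma 2.1.** *Let $q_1,\dots,q_s$ be quadratic forms, possibly dependent, generating an ideal of height less than $s$. Then for some $d\ge1$ the set*
$$Z_d=\Big\{\lambda\in k^s:\operatorname{rank}\sum\lambda_iq_i\le2d-2\Big\}$$
*has dimension at least $d$.*

*Proof.* Fix $s$ and the number $m$ of variables. By Chevalley's theorem and the constructibility of fibre dimension, the counterexamples form a constructible subset of an affine space over $\mathbb Z$. If this set is nonempty, it has a point over a finite field.

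So suppose that the $q_i$ are defined over a finite field and that $\dim Z_d\le d-1$ for all $d$. Let $\mathbb F_Q$ be a finite extension, with a nontrivial additive character $\chi$. The number of common zeros over $\mathbb F_Q$ is
$$Q^{-s}\sum_{\lambda\in\mathbb F_Q^s}\ \sum_{x\in\mathbb F_Q^m}\chi\Big(\sum\lambda_iq_i(x)\Big).$$
If $q$ has rank $\rho$, then
$$\Big|\sum_x\chi(q(x))\Big|^2=Q^m\sum_{y\in\operatorname{rad}b_q}\chi(q(y))\in\{0,Q^{2m-\rho}\}.$$
The $\lambda$ giving rank $\rho$ lie in $Z_{\lceil\rho/2\rceil+1}$, so there are $O(Q^{\lceil\rho/2\rceil})$ of them. Hence there are $O(Q^{m-s+1/2})$ common zeros. Since the zero set has dimension at least $m-s+1$, this contradicts the Lang–Weil estimate [8]. ∎

**Proposition 2.2.** *An $n$-dimensional space $V$ of quadrics lies in a subalgebra generated by a regular sequence of at most $2^n$ linear and quadratic forms.*

*Proof.* We may assume that a basis of $V$ is not a regular sequence. Call $(V_0,W)$ a *good pair* if $V_0\subseteq V$ has dimension $r\ge2$, $W$ is a space of linear forms, $V_0\subseteq k[W]$, and $\dim W\le2^r$.

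*A good pair exists.* Apply Lemma 2.1 to a basis of $V$, and view $Z_d$ as a subset of $V$. Here $d\ge2$, since $Z_1=\{0\}$. Note that $d^2-1\le2^d$.

If $Z_d$ contains $d+1$ independent quadrics, they involve at most $(d+1)(2d-2)\le2^{d+1}$ linear forms. This gives a good pair.

Otherwise $Z_d$ is dense in a $d$-dimensional subspace $V_0$. Choose a basis $p_1,\dots,p_d\in Z_d$ of $V_0$ such that $b_{p_1}$ has maximal rank among the polar forms of elements of $V_0$. Each $b_{p_i}$ restricts to zero on $\operatorname{rad}b_{p_1}$, since otherwise a general $b_{p_1}+tb_{p_i}$ would have larger rank.

The image of $\operatorname{Rad}p_1$ in $E/\operatorname{Rad}p_i$ is therefore totally isotropic. Its dimension is at most $\lfloor(\operatorname{rank}p_i+1)/2\rfloor\le d-1$. That dimension equals $\dim\big((W(p_1)+W(p_i))/W(p_1)\big)$. Thus
$$\dim\sum_iW(p_i)\le(2d-2)+(d-1)^2=d^2-1\le2^d,$$
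and again we have a good pair.

*Conclusion.* Take a good pair with $r$ maximal, and a basis $q_1,\dots,q_{n-r}$ of a complement of $V_0$ in $V$. Suppose that the $q_i$ are not a regular sequence modulo $(W)$. By Lemma 2.1, for some $d\ge1$ the complement contains $d$ independent quadrics of rank at most $2d-2$ modulo $(W)$.

Each of these can be written using $W$ and at most $\dim W+2d-2$ further linear forms. Adjoin the $d$ quadrics to $V_0$ and these linear forms to $W$. Since $r\ge2$, the new $W$ has dimension at most
$$(d+1)2^r+4\binom d2\le2^r\Big(1+d+\binom d2\Big)\le2^{r+d}.$$
This contradicts maximality. So a basis of $W$ together with the $q_i$ is a regular sequence. Its length is at most $2^r+n-r\le2^n$. ∎

A polynomial ring is free over the subalgebra generated by a homogeneous regular sequence. Hilbert's syzygy theorem over that subalgebra now gives $B(n)\le2^n$, as in [1, Lemma 3.3].

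## 3. Frames and a small counterexample

From now on polynomials need not be homogeneous, and *quadratic* means of degree at most two. The letters $T,T'$ denote polynomial rings over $k$.

**Lemma 3.1.** *Let $J\subset T$ be generated by $n$ polynomials of degree at most $d$. If a nonzero element of $T/J$ is killed by $N$ distinct variables, then the ideal $I\subset S=T[\omega]$ obtained by homogenizing each generator to degree $d$ has $\operatorname{pd}(S/I)\ge N$.*

*Proof.* The ideal $J$ has an associated prime of height at least $N$. So does $I$, because $(S/I)_\omega\cong(T/J)[\omega^{\pm1}]$. Apply the Auslander–Buchsbaum formula at that prime. ∎

*Proof of Theorem B(2).* Put $m=n-3\ge4$ and
$$I=(x_1^2-\omega v,\ v^2,\ x_2^2,\dots,x_m^2,\ F,\ G),$$
$$F=\sum_{i=1}^m x_iu_i,\qquad G=u_1^2+\sum_{i=1}^m x_ia_i .$$
The radical of $I$ is $(v,x_1,\dots,x_m,u_1)$, of height $n-1$.

Set $\omega=1$ and compute in the quotient, where $v=x_1^2$ and $x_1^4=0$. Let $s=x_1^3x_2\cdots x_m$ and $s_j=s/x_j$. Setting all $u_i$ and $a_i$ to zero shows that $s\ne0$. Clearly $v$ and the $x_i$ kill $s$. Moreover,
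$$0=s_jF=u_js,\qquad 0=\frac{s}{x_1^2}F=u_1s_1,\qquad 0=\frac{s}{x_1x_j}F=u_1s_j+u_js_1\quad(j\ge2).$$
The last two relations give $u_1^2s_j=0$ for all $j$. Hence $0=s_jG=a_js$. So $3m+1=3n-8$ variables kill $s$, and Lemma 3.1 applies. ∎

A **frame** for ring elements $f_1,\dots,f_N$ in a module consists of module elements $s\neq0,s_1,\dots,s_N$ with
$$f_is=0,\qquad f_is_j=\delta_{ij}s .$$
An **$N$-frame** in $T/J$ is a frame for $N$ distinct variables of $T$.

Our basic example, for $N\ge2$, is
$$A_N=k[\sigma,\tau]/(\sigma^N,\tau^N),\qquad \mu_i=\sigma^i\tau^{N-1-i}\quad(0\le i<N).$$
The elements $s=(\sigma\tau)^{N-1}$ and $s_j=s/\mu_j$ form a frame for the $\mu_i$.

Let $\kappa(N)$ be the least number of quadratic polynomials whose quotient ring has an $N$-frame. The squares of $N$ variables show that $\kappa(N)\le N$. Put $\varphi(n)=\max\{N:\kappa(N)\le n\}$. By Lemma 3.1, $B(n)\ge\varphi(n)$. For fixed integers $r\ge2$ and $t\ge1$, iteration shows that
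$$\kappa(rN)\le\kappa(N)+t\ \text{ for all large }N\quad\Longrightarrow\quad\liminf\varphi(n)^{1/n}\ge r^{1/t}.\tag{2}$$

## 4. Replacing many equations by few

Let $T'$ be obtained from $T$ by adjoining variables. We say that $J'\subset T'$ **simulates** $J\subset T$ if $T/J$ is isomorphic, as a $T$-module, to a direct summand of $T'/J'$.

Frames in $T/J$ then give frames in $T'/J'$. Simulation is transitive. By tensoring, it is preserved when we adjoin the same new variables to both sides, or add the same equations from $T$ to both sides. So in a system of equations we may replace any subsystem by a simulation that uses fresh auxiliary variables.

**Lemma 4.1.** *Let $R$ be a finitely generated $k$-algebra containing a frame for $f_1,\dots,f_N\in R$. Let $g_{li}\in T$ for $1\le l\le t$ and $1\le i\le N$. Then the defining equations of $R$, together with the $t$ equations $\sum_if_ig_{li}=0$, simulate the ideal generated by all the $g_{li}$.*

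*Proof.* Let $M=(R\otimes_kT)/(\sum_if_ig_{li}:1\le l\le t)$. Multiplying the $l$-th equation by $s_j$ gives $g_{lj}s=0$. So $1\mapsto s$ defines a $T$-linear map $T/(g_{li})\to M$. If $\lambda:R\to k$ is a linear functional with $\lambda(s)=1$, then $\lambda\otimes1$ induces a left inverse. ∎

An **$N$-pencil** is a list of at most $N$ polynomials $va_i+v'b_i$, where $v,v',a_i,b_i$ have degree at most one and $v,v'$ do not depend on $i$. Let $\operatorname{cost}_N(J)$ be the least value of $a+3b$ such that $J$ is simulated by $a$ quadratic polynomials together with $b$ $N$-pencils. Cost is subadditive on sums of ideals.

**Lemma 4.2.** *If $T/J$ has an $N'$-frame, then $\kappa(N')\le\kappa(N)+\operatorname{cost}_N(J)$.*

*Proof.* Choose $R$ defined by $\kappa(N)$ quadratic polynomials, with a frame for variables $f_1,\dots,f_N$. Apply Lemma 4.1 to all the pencils at once. Each becomes a single equation $\sum f_i(va_i+v'b_i)=0$. With two new variables, this amounts to the three quadratic equations
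$$y=\sum f_ia_i,\qquad y'=\sum f_ib_i,\qquad vy+v'y'=0.\qquad∎$$

**Lemma 4.3.** *Let $J$ be generated by any number of quadratic polynomials in $M\ge2$ variables. If $N\ge(M^2+1)^2$, then $\operatorname{cost}_N(J)\le36$.*

*Proof.* Put $D=M^2$. Consider a polynomial $G=\sum_{0\le i,j\le D}\sigma^i\tau^ja_{ij}$ with $\deg a_{ij}\le1$. Horner's equations
$$h_{ij}=a_{ij}+\sigma h_{i+1,j},\qquad g_j=h_{0j}+\tau g_{j+1},$$
with the convention $h_{D+1,j}=g_{D+1}=0$, form two $N$-pencils. They merely define new variables, and they give $g_0=G$.

Call the given variables $x_0,\dots,x_{M-1}$, and adjoin variables $\sigma,\tau$ and $z_{ij}$ for $0\le i,j<M$. Using ten pencils, introduce variables equal to $\sigma^D$, $\tau^D$ and
$$G_1=\sum_i\sigma^i\tau^{M-1-i}x_i,\qquad G_2=\sum_j\sigma^{Mj}\tau^{M(M-1-j)}x_j,$$
$$G_3=\sum_{i,j}\sigma^{i+Mj}\tau^{D-1-i-Mj}z_{ij}.$$
Impose the three equations $\sigma^D=0$, $\tau^D=0$ and $G_3=G_1G_2$, which are now quadratic.

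Over $A_D$ the last equation reads $\sum\mu_{i+Mj}(z_{ij}-x_ix_j)=0$. By Lemma 4.1, we have simulated all the equations $z_{ij}=x_ix_j$. Modulo these, $J$ is generated by at most $M^2+M+1$ polynomials of degree at most one, which form one more pencil. The total cost is $30+3+3$. ∎

A *straight-line program* starts from variables and scalars, and at each step adds or multiplies two earlier results. Its size is the number of input variables plus the number of steps. By repeated squaring, $N$-th powers have programs of size $O(\log N)$. So does
$$\Gamma_N(a,b)=\sum_{i=0}^{N-1}a^ib^{N-1-i},$$
which is an entry of $\left(\begin{smallmatrix}a&1\\0&b\end{smallmatrix}\right)^N$.

**Proposition 4.4.** *For each $N$, let $J_N\subset T=k[x,y]$, where the variables $x$ include $x_0,\dots,x_{N-1}$. Suppose that $J_N$ is generated by*

- *some polynomials $p_j(y)$;*
- *the $N$ polynomials $x_i-X_i(y)$, for $0\le i<N$;*
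- *$t$ polynomials $q_l(x)-g_l(y)$, with each $q_l$ quadratic.*

*Suppose that a straight-line program of size $O(\log N)$ computes all the $p_j$, all the $g_l$, and*
$$G=\sum_{i=0}^{N-1}\sigma^i\tau^{N-1-i}X_i(y),$$
*where $\sigma,\tau$ are new variables. Then $\operatorname{cost}_N(J_N)\le t+40$ for all large $N$.*

*Proof.* Put $m=N-1$, $\mu_i=\sigma^i\tau^{m-i}$, and
$$R=k[\sigma,\tau,w_0,\dots,w_m]\big/\big(\sigma^{m+1},\ \tau^{2m+1},\ w_0-\tau^m,\ \tau w_{i+1}-\sigma w_i\ (0\le i<m)\big).$$
We claim that the equations of $R$, together with $\sum w_ix_i=G$, simulate the $N$ equations $x_i=X_i$.

In $R$ we have $\tau^iw_i=\sigma^i\tau^m$, so $\tau^m(w_i-\mu_i)=0$. For $s=\sigma^m\tau^{2m}$ and $s_j=\sigma^{m-j}\tau^{m+j}$, this gives
$$w_is_j=\mu_is_j=\delta_{ij}s.$$
Multiplying $\sum w_ix_i=G$ by $s_j$ yields $(x_j-X_j)s=0$. So $1\mapsto s$ defines a $T$-linear map
$$T/(x_i-X_i:0\le i<N)\longrightarrow(R\otimes_k T)\big/\big(\textstyle\sum w_ix_i-G\big).$$
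A left inverse is induced by the homomorphism $R\to k[\sigma,\tau]/(\sigma^{m+1},\tau^{2m+1})$ with $w_i\mapsto\mu_i$, followed by taking the coefficient of $s$. This proves the claim.

Extend the program so that it also computes $\sigma^{m+1}$, $\tau^m$ and $\tau^{2m+1}$. Introduce one variable and one quadratic equation for each step. Together with
$$p_j=0,\qquad\sigma^{m+1}=0,\qquad\tau^{2m+1}=0,\qquad w_0=\tau^m,$$
these form a quadratic system in $O(\log N)$ variables. By Lemma 4.3, it costs at most $36$ for large $N$.

What remains is the pencil $(\tau w_{i+1}-\sigma w_i)_i$ and the $t+1$ equations $\sum w_ix_i=G$ and $q_l=g_l$. The latter are now quadratic. The total cost is at most $36+3+t+1$. ∎

## 5. Lower bounds over every field

*Proof of Theorem B(1).* Fix $L\ge1$, and put $N_j=3^jN$ for $0\le j\le L$. For each $j$, take variables $\sigma_j,\tau_j$ and a vector $x^{(j)}$ of $N_j$ variables. Put
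$$X^{(j)}=(\sigma_j^i\tau_j^{N_j-1-i})_{0\le i<N_j}.$$
Cut $x^{(j+1)}$ and $X^{(j+1)}$ into three consecutive pieces of length $N_j$, indexed by $l=0,1,2$. Let $J_N$ be given by the equations
$$\sigma_j^{N_j}=\tau_j^{N_j}=0\quad(0\le j\le L),\qquad x^{(0)}=X^{(0)},$$
$$x^{(j)}\cdot x^{(j+1),l}=X^{(j)}\cdot X^{(j+1),l}\qquad(0\le j<L,\ l=0,1,2).$$

After eliminating $x^{(0)}$, the three equations with $j=0$ in the last line become
$$X^{(0)}\cdot(x^{(1),l}-X^{(1),l})=0.$$
By Lemma 4.1 with $R=A_{N_0}$, our system simulates the analogous system on levels $1,\dots,L$, with $x^{(1)}=X^{(1)}$. Repeating this, we reach the ring $A_{N_L}$ with $x^{(L)}=X^{(L)}$. So the quotient by $J_N$ has a $3^LN$-frame.

Each right-hand side $X^{(j)}\cdot X^{(j+1),l}$ equals
$$\sigma_{j+1}^{lN_j}\tau_{j+1}^{(2-l)N_j}\,\Gamma_{N_j}(\sigma_j\sigma_{j+1},\tau_j\tau_{j+1}).$$
The polynomial $G$ of Proposition 4.4 is $\Gamma_N(\sigma\sigma_0,\tau\tau_0)$. Hence that proposition applies, and Lemma 4.2 gives
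$$\kappa(3^LN)\le\kappa(N)+3L+40$$
for large $N$. Using (2) and letting $L\to\infty$, we obtain $\liminf\varphi(n)^{1/n}\ge3^{1/3}$. ∎

*Proof of Theorem C.* Let $\varphi_d(n)$ be the largest $N$ for which some quotient by $n$ polynomials of degree at most $d$ has an $N$-frame. It is nondecreasing in $n$ and $d$, and $B(n,d)\ge\varphi_d(n)$.

Given an $N$-frame, Lemma 4.1 replaces $N$ equations of degree at most $d$ by one equation of degree at most $d+1$. Hence
$$\varphi_{d+1}(n+1)\ge\varphi_d(\varphi_{d+1}(n)).\tag{3}$$

The functions $a_d(t)=2\uparrow^{d-1}t$ are defined by
$$a_2(t)=2^t,\qquad a_{d+1}(0)=1,\qquad a_{d+1}(t+1)=a_d(a_{d+1}(t)).$$
Since $3^{1/3}>\sqrt2$, the previous proof gives $n_0$ with $\varphi_2(n_0+2t)\ge n_0+2\cdot2^t$ for all $t\ge0$.

We show that $\varphi_d(n_0+2t)\ge n_0+2a_d(t)$, by induction on $d$ and then on $t$. The case $t=0$ follows from $\varphi_d\ge\varphi_2$. For the inductive step, (3) gives
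$$\varphi_{d+1}(n_0+2t+2)\ge\varphi_d\big(n_0+2a_{d+1}(t)\big)\ge n_0+2a_{d+1}(t+1).$$
Finally, the Ackermann-type function $a_d(d)$ eventually exceeds every primitive recursive function of $d$. ∎

## 6. The sharp rate in characteristic zero

Assume $\operatorname{char}k=0$. To double the frame with each equation, we pair new variables with all the earlier ones, and not only with those of the last level.

### 6.1. The construction

Fix $L\ge2$ and put $r=2^L$. For $N\ge2$ and $H\ge1$, let $A$ be the tensor product of $rH$ copies of $A_N$, indexed by $1\le l\le r$ and $1\le p\le H$. Define vectors $X_1,\dots,X_r\in A^N$ by
$$X_{l,i}=\sum_{p=1}^H\sigma_{lp}^i\tau_{lp}^{N-1-i}.$$
Adjoin vectors $x_1,\dots,x_r$, each consisting of $N$ variables. Let $C=C_{N,H}$ be the quotient of $A[x_1,\dots,x_r]$ by the equations $x_1=X_1$ and the $L$ equations
$$\sum_{l=1}^hx_l\cdot x_{2h+1-l}=\sum_{l=1}^hX_l\cdot X_{2h+1-l}\qquad(h=1,2,4,\dots,r/2).\tag{$E_h$}$$
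The substitution $x_l\mapsto X_l$ is a retraction $C\to A$, so $A\subseteq C$.

We will show that, for a suitable $H$ independent of $N$, all but a bounded number of the $rN$ variables $x_{l,i}$ have a common frame in $C$.

### 6.2. Jets

In §§6.2 and 6.3, a *tuple* or an *ideal* means a choice of one in each ring $C_{N,H}$. Lengths of tuples may vary with $N$ and $H$. **All quantified orders and exponents are required to be independent of $N$ and $H$.**

A **jet of order $K$** for a tuple $z$ is a family $(e_\alpha)_{|\alpha|\le K}$ of elements of $C$ such that
$$z_ie_\alpha=e_{\alpha-\varepsilon_i}.$$
Here $\alpha$ is a multi-index, $\varepsilon_i$ is a unit vector, and the right side is zero if $\alpha_i=0$. Equivalently, the polynomial $e(\xi)=\sum e_\alpha\xi^\alpha$ satisfies $(z_i-\xi_i)e\equiv0$ modulo $(\xi)^{K+1}$.

For $a\le K$, let $D_a^K(z)$ be the ideal generated by the coefficients $e_\alpha$ with $|\alpha|\le a$ of all jets of order $K$ for $z$. It decreases as $K$ increases.

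Given a jet of order $K$ for a concatenation $(z,z')$, fixing the $z'$-exponent $\beta$ gives a jet of order $K-|\beta|$ for $z$. We call this *slicing*. It shows that $D_a^{K+a}(z,z')\subseteq D_a^K(z)$.

We make two definitions.

- An ideal $U$ is **small on $z$** if for every $a$ there are $c,K$ with $U^cD_a^K(z)=0$.
- We write $z\preceq z'$ if for every $a$ there is $a'$ such that, for every $K'\ge a'$, there is $K$ with $D_a^K(z)\subseteq D_{a'}^{K'}(z')$.

The following facts are immediate. The ideal $(z)$ is small on $z$. A sum of two ideals small on $z$ is small on $z$. An ideal small on $z$ is small on $(z,z')$. The relation $\preceq$ is transitive. If $z\preceq z'$ and $U$ is small on $z'$, then $U$ is small on $z$.

**Lemma 6.1 (translation).** *Let $X,u$ be tuples of equal length. If $U=(u)$ is small on $z$, then $(z,X,z')\preceq(z,X+u,z')$ for every tuple $z'$.*

*Proof.* Given $a$, choose $c,K_0$ with $U^cD_a^{K_0}(z)=0$, and put $a'=a+c$. Given $K'\ge a'$, choose $c',K_1$ with $U^{c'}D_{K'}^{K_1}(z)=0$. Put $K=K_0+K_1+2K'+c'$.

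Let $e(\zeta,\xi,\eta)$ be a jet of order $K$ for $(z,X,z')$. Let $P$ be the sum of its terms with
$$\deg_\zeta\le K',\qquad\deg_\xi\le K'+c',\qquad\deg_\eta\le K'.$$
By slicing, $U^{c'}$ kills all coefficients of $P$, and $U^c$ kills those of $\zeta$-degree at most $a$. The same then holds for
$$\widetilde P=P(\zeta,\xi-u,\eta).$$

The polynomials $(z_i-\zeta_i)\widetilde P$ and $(z'_i-\eta_i)\widetilde P$ have only terms of degree $K'+1$ in $\zeta$ and in $\eta$, respectively. The polynomial $(X_i-\xi_i)P$ has only terms of $\xi$-degree $K'+c'+1$, and $U^{c'}$ kills its coefficients. Substituting $\xi-u$ for $\xi$, we see that $(X_i+u_i-\xi_i)\widetilde P$ has only terms of $\xi$-degree greater than $K'$. So $\widetilde P$, truncated to total degree $K'$, is a jet of order $K'$ for $(z,X+u,z')$.

Finally, $P=\widetilde P(\zeta,\xi+u,\eta)$. For $|\alpha|+|\beta|+|\gamma|\le a$, this expresses $e_{\alpha,\beta,\gamma}$ as an integer combination of the elements $u^\delta\widetilde P_{\alpha,\beta+\delta,\gamma}$. These vanish when $|\delta|\ge c$. Hence $e_{\alpha,\beta,\gamma}\in D_{a'}^{K'}(z,X+u,z')$. ∎

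**Lemma 6.2 (vanishing).** *Let $x,v$ be tuples of equal length. If $J$ is small on $z$ and $x\cdot v\in J$, then $(v)$ is small on $(z,x)$.*

*Proof.* Given $a$, choose $c$ and $K_0\ge a$ with $J^cD_a^{K_0}(z)=0$. Take a jet of order $K_0+a+c$ for $(z,x)$, and fix a $z$-exponent of degree at most $a$. This gives a jet $(e_\beta)_{|\beta|\le a+c}$ for $x$. By slicing, all these $e_\beta$ are killed by $J^c$.

Let $M_b$ be the ideal generated by the $e_\beta$ with $|\beta|=b$. We claim that
$$(v)^{b+1}M_b\subseteq(x\cdot v)M_{b+1}\qquad(b<a+c).\tag{4}$$

In a polynomial ring $k[Y,V]$, consider the operator $\Delta=\sum_iV_i\,\partial/\partial Y_i$. Together with $\sum_iY_i\,\partial/\partial V_i$, it generates an action of $\mathfrak{sl}_2$ on the forms of degree $2b+1$. The forms of bidegrees $(b+1,b)$ and $(b,b+1)$ are the weight spaces of weights $-1$ and $1$. In characteristic zero, $\Delta$ therefore maps the first space onto the second.

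Define a linear map $\theta$ on these two spaces by $\theta(Y^\beta V^\gamma/\beta!)=v^\gamma e_\beta$. The jet relations give $\theta(\Delta P)=(x\cdot v)\theta(P)$. This proves (4).

Applying (4) $c$ times gives
$$(v)^{c(a+c)}M_b\subseteq J^cM_{b+c}=0\qquad(b\le a).$$
The exponent does not depend on the lengths of the tuples, so $(v)$ is small on $(z,x)$. ∎

### 6.3. Passing from $X$ to $x$

Put $u_l=x_l-X_l$ and $U_l=(u_l)$. Write $X_{<i}=(X_1,\dots,X_{i-1})$.

**Proposition 6.3.** *For every $i$, the ideal $U_i$ is small on $X_{<i}$. Consequently $(X_1,\dots,X_r)\preceq(x_1,\dots,x_r)$.*

*Proof.* We have $U_1=0$. Suppose the first assertion holds for all indices up to $h$, where $h\le r/2$ is a power of two. Write $l^*=2h+1-l$. Fix $i\le h$; we prove the assertion for $i^*$.

Let $Y=(X_{l^*})_{i<l\le h}$. Up to ordering, $X_{<i^*}=(X_1,\dots,X_h,Y)$. Apply Lemma 6.1 to replace $X_l$ by $x_l$, successively for $l=h,h-1,\dots,i$. This gives
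$$X_{<i^*}\preceq(X_{<i},x_i,\dots,x_h,Y).\tag{5}$$

By the inductive hypothesis, the ideal
$$J=(X_{<i})+(Y)+U_1+\dots+U_i$$
is small on $z=(X_{<i},Y)$. Equation $(E_h)$ can be rewritten as
$$\sum_{l=1}^h\big(x_l\cdot u_{l^*}+u_l\cdot X_{l^*}\big)=0 .$$
Every term $u_l\cdot X_{l^*}$ lies in $J$: use the first factor if $l\le i$, and the second if $l>i$. For $l<i$, the entries of $x_l=X_l+u_l$ lie in $J$. Therefore
$$\sum_{l=i}^hx_l\cdot u_{l^*}\in J .$$
By Lemma 6.2, $U_{i^*}$ is small on $(z,x_i,\dots,x_h)$. By (5), it is small on $X_{<i^*}$. This completes the induction.

The second assertion follows by applying Lemma 6.1 successively for $l=r,r-1,\dots,1$. ∎

### 6.4. Proof of the lower bound in Theorem A

Write $X=(X_1,\dots,X_r)$ and $x=(x_1,\dots,x_r)$. By Proposition 6.3, there are integers $a'$ and $K\ge1$, independent of $N$ and $H$, such that
$$D_0^K(X)\subseteq D_{a'}^{a'+1}(x)\tag{6}$$
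in every ring $C_{N,H}$. Now fix $H=K$.

*The left side of (6) is nonzero.* Fix $l$, and let $s_p,s_{p,i}$ be the standard frame in the copy of $A_N$ indexed by $(l,p)$. Expand
$$\prod_{p=1}^H\Big(s_p+\sum_i\xi_is_{p,i}\Big)=\sum_{b=0}^HP_b,$$
where $P_b$ is homogeneous of degree $b$ in $\xi$. The frame relations give
$$X_{l,i}P_0=0,\qquad X_{l,i}P_b=(H-b+1)\,\xi_iP_{b-1}\quad(1\le b\le H).$$
So $\sum_b(H-b)!\,P_b$ is a jet of order $H$ for $X_l$, with constant term $H!\prod_ps_p$.

Multiply these jets over all $l$, using separate variables $\xi$ for each $l$, and truncate to degree $H$. The result is a jet of order $H$ for $X$. Its constant term is nonzero in $A$, hence in $C$.

*A large frame.* By (6), there is a jet $(e_\beta)$ of order $a'+1$ for $x$ with some $e_\alpha\ne0$ and $|\alpha|\le a'$. At least $rN-a'$ coordinates $j$ have $\alpha_j=0$. The elements $s=e_\alpha$ and $s_j=e_{\alpha+\varepsilon_j}$ form a frame for the corresponding variables. So $C_{N,H}$ has a $2^{L-1}N$-frame for all large $N$.

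*The cost.* The equations of $C_{N,H}$ have the shape required in Proposition 4.4, with $t=L$ and with the $\sigma_{lp},\tau_{lp}$ as the variables $y$. We have
$$X_l\cdot X_{l'}=\sum_{p,p'}\Gamma_N(\sigma_{lp}\sigma_{l'p'},\tau_{lp}\tau_{l'p'}),\qquad G=\sum_p\Gamma_N(\sigma\sigma_{1p},\tau\tau_{1p}).$$
Since $L$ and $H$ are fixed, these polynomials and all the $\sigma_{lp}^N,\tau_{lp}^N$ are computed by a program of size $O(\log N)$. Proposition 4.4 and Lemma 4.2 give
$$\kappa(2^{L-1}N)\le\kappa(N)+L+40$$
for all large $N$. By (2),
$$\liminf_{n\to\infty} B(n)^{1/n}\ge2^{(L-1)/(L+40)} .$$
Letting $L\to\infty$ and using the bound $B(n)\le2^n$ from §2 completes the proof of Theorem A. ∎
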